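\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,array}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fgl}{\mathfrak{gl}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\GL}{\mathrm{GL}}
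\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{innerthm}{Theorem}
\newenvironment{customthm}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{On the Gelfand property for real and $p$-adic symmetric pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Aizenbud and Gourevitch conjectured that, over any local field of characteristic zero, every symmetric pair is regular and every stable symmetric pair is a Gelfand-Kazhdan pair. The complex case was settled recently. We decide both conjectures over all the remaining fields. We first prove them over the real numbers, by introducing transparent pairs and showing that all indecomposable pairs are transparent. We then construct a real Chevalley involution commuting with a given involution, and deduce that every stable symmetric pair of a connected real reductive group is a Gelfand pair. Finally, we disprove both conjectures over every $p$-adic field, by means of a form of $(\Spin_5,\Spin_4)$ which is stable, is not regular, and has a unitary representation of multiplicity at least two.
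\end{abstract}

\maketitle

\section{Introduction}

A group $G$ and a subgroup $H$ form a Gelfand pair when no irreducible representation of $G$ carries two linearly independent $H$-invariant functionals. For a compact symmetric pair with involution $\theta$, it is enough that the anti-involution $\sigma(g)=\theta(g)^{-1}$ preserve every double coset of $H$. This work is about the extent to which the same principle holds for reductive groups over a local field of characteristic zero.

In this generality, the method of Gelfand and Kazhdan \cite{GK} requires $\sigma$ to fix all bi-$H$-invariant distributions, in which case one speaks of a GK-pair. A necessary condition is stability, that is, that $\sigma$ preserve the closed double cosets. Aizenbud and Gourevitch conjectured that it is also sufficient \cite[Conj.~3]{AG}. They reduced this statement to a linear one, their conjecture that all symmetric pairs are regular \cite[Conj.~4]{AG}. Over $\C$, either statement implies a conjecture of van Dijk \cite{vD}.

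Regularity was established over all these fields for several classical families \cite{AG,AG10} and for nice pairs \cite{Aiz}, and Carmeli gave a cohomological method to decide stability \cite{Car}. Over $\C$, Rubio \cite{Rub} proved the Gelfand property for eight exceptional pairs and a family of Spin pairs, and reduced the conjectures to three classical families and the pair $(E_7,E_6+\C)$. The complex case was completed in 2026. Li, Xiao and Yu \cite{LXY} proved that all complex symmetric pairs are regular, and Ge \cite{Ge} proved regularity for connected complex groups and the Gelfand property whenever $G/H$ is connected.

Here we settle the two conjectures of Aizenbud and Gourevitch over all the other fields. First, we prove them over $\R$.

\begin{customthm}{\ref{theo:regular}}
Every symmetric pair over an archimedean local field is regular.
\end{customthm}

\noindent The group need not be connected, and the complex case is recovered by restriction of scalars. The additional difficulty over $\R$ comes from the components of groups of real points. They produce new semi-invariants for the classical pairs, and they make it necessary to analyse $(E_7,D_6+A_1)$, for which there is nothing to prove over $\C$.

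Secondly, we obtain multiplicity one. As in \cite{Rub}, the last step uses a Chevalley involution, which now has to be compatible with the real structure.

\begin{customthm}{\ref{theo:gelfand}}
An archimedean symmetric pair $(G,H)$ is a GK-pair if and only if it is stable. A stable pair is a Gelfand pair \`a la Gross and a unitary Gelfand pair, and it is a Gelfand pair if $G$ is connected as an algebraic group.
\end{customthm}

Finally, we show that the hypothesis on the field cannot be removed.

\begin{customthm}{\ref{theo:padic}}
Over every non-archimedean local field of characteristic zero, there is a form of $(\Spin_5,\Spin_4)$ which is stable but is neither regular nor a unitary Gelfand pair. In particular, it is not a GK-pair.
\end{customthm}

\noindent Thus, \emph{each of Conjectures 3 and 4 of \cite{AG} holds over a local field of characteristic zero if and only if the field is archimedean}. We do not address whether a real Gelfand pair must be stable, nor which $p$-adic pairs are regular.

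Several of our tools come from earlier work. Gaussian test functions were used for complex classical pairs in \cite{LXY,Ge}, and Lemma \ref{lem:gauss} is the real version of that argument. The homogeneity argument of Lemma \ref{lem:weights} goes back to Harish-Chandra, and appears for symmetric pairs in \cite{Sek,AG}. For $(E_7,E_6+\C)$, the slice at the subregular orbit is used in \cite{LXY,Ge}, and the boundary orbit of Lemma \ref{lem:transport} is used, with a different calculation, in \cite{LXY}. A precedent for Theorem \ref{theo:padic} is the discovery by Rader and Rallis \cite{RR} that regular orbital integrals need not be dense for $p$-adic symmetric spaces.

Section \ref{sec:criterion} recalls the basic notions and reduces regularity to a property of indecomposable pairs of Lie algebras, which we call transparency. Section \ref{sec:classical} proves it for the classical pairs that are not nice, and Section \ref{sec:exceptional} for the nice and the exceptional ones. Section \ref{sec:real} contains the consequences for archimedean pairs. Section \ref{sec:padic}, which only depends on Section \ref{sec:notions}, contains the counterexample.

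\section{The Aizenbud-Gourevitch criterion and transparent pairs}\label{sec:criterion}

\subsection{Gelfand properties, stability and regularity}\label{sec:notions}

A symmetric pair $(G,H,\theta)$ over a local field of characteristic zero consists of a reductive algebraic group $G$, not necessarily connected, an involution $\theta$, and $H=G^\theta$. We use the same letters for the groups of rational points. We write $\fg=\fh\oplus\fp$ for the eigenspace decomposition of $\theta$, and $\cS^*$ for Schwartz distributions.

Representations are smooth and admissible, and of Casselman-Wallach type in the archimedean case. Put $m(\pi)=\dim\Hom_H(\pi,\C)$. Following the terminology of \cite{Rub}, the pair is
\begin{itemize}
\item a \textbf{Gelfand pair} if $m(\pi)\leq 1$ for all irreducible $\pi$,
\item a \textbf{Gelfand pair \`a la Gross} if $m(\pi)m(\pi^\vee)\leq1$ for all irreducible $\pi$,
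\item a \textbf{unitary Gelfand pair} if $m(\pi)\leq 1$ for all irreducible unitarizable $\pi$.
\end{itemize}
Each property implies the next one. The pair is \textbf{stable} (good, in \cite{AG}) if $\sigma$ preserves every closed double coset of $H$, and it is a \textbf{GK-pair} if $\sigma$ acts trivially on $\cS^*(G)^{H\times H}$.

Let $\cQ\fp=\fp/\fp^H$ and let $\cR\fp\subset\cQ\fp$ be the complement of the null cone. An element $g\in G$ is admissible if $\Ad g$ commutes with $\theta$ and its restriction to $\fp$ normalizes the image of $H$, squares into that image, and preserves every closed $H$-orbit. The pair is \textbf{regular} if, for every admissible $g$,
$$\cS^*(\cR\fp)^H\subseteq\cS^*(\cR\fp)^{\Ad g}\quad\Longrightarrow\quad\cS^*(\cQ\fp)^H\subseteq\cS^*(\cQ\fp)^{\Ad g}.$$

\begin{theorem}[\cite{AG}, Thms. 7.4.5 and 8.1.5]\label{theo:AG}
A stable pair is a GK-pair if it and all its descendants are regular. A GK-pair is a Gelfand pair \`a la Gross.
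\end{theorem}

About descendants we only need to know that they are symmetric pairs over the same field.

\subsection{Definition of a transparent pair}

By an \textbf{indecomposable pair} we mean a real semisimple Lie algebra $\fg$ with an involution $\theta\neq1$ and no proper non-zero $\theta$-stable ideal. Put $F=\C$ if $\fg$ is a complex simple Lie algebra and $\theta$ is complex linear, and $F=\R$ otherwise. Write $\fg_\C=\fg\otimes_F\C$. Either $\fg_\C$ is simple, or $\theta$ exchanges its simple factors in pairs.

Let $A$ be the group of $F$-linear automorphisms of $\fg$ commuting with $\theta$. Let $A_*\subseteq A$ be the image of the $F$-points of $(G^{sc})^\theta$, where $G^{sc}$ is the simply connected algebraic group of $\fg$. It is an open normal subgroup of finite index. Let $\cN\subset\fp$ be the nilpotent cone, and let $\cC$ be the space of $T\in\cS^*(\fp)^{A_*}$ such that both $T$ and its Fourier transform, for the Killing form, are supported on $\cN$.

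\begin{definition}
An irreducible representation of $\pi_0(A)$ is \textbf{visible} if it has a non-zero vector fixed by the stabilizer of some semisimple element of $\fp$. The pair is \textbf{transparent} if every irreducible representation occurring in $\cC$ is visible.
\end{definition}

Note that a representation is visible if and only if its dual is.

\subsection{Products, coverings and components}

\begin{proposition}\label{prop:assembly}
If all indecomposable pairs are transparent, then all real symmetric pairs are regular.
\end{proposition}

\begin{proof}
Let $g$ be admissible and satisfy the hypothesis on $\cR\fp$. We must show that an $H$-invariant $T\in\cS^*(\cQ\fp)$ with $gT=-T$ is zero. Write $\cQ\fp=\fz\oplus\bigoplus\fp_i$, where $\fz$ comes from the centre of $\fg$ and the $\fp_i$ from the indecomposable summands $\fg_i$ of $[\fg,\fg]$. The null cone is $\{0\}\times\prod\cN_i$. The group generated by $H$ and $g$ acts on $\fz$ through a finite group, so it preserves an inner product there, and it preserves the Killing form. The corresponding Fourier transform $\widehat T$ has the same equivariance as $T$, so both are supported on the null cone.

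If $\fz\neq0$, then $T$ is killed by a power of a coordinate $z$ of $\fz$ and by a power of $\partial_z$, so $T=0$. Assume that $\fz=0$ and $T\neq0$. As $(G^{sc})^\theta$ maps into $H$, the distribution $T$ generates a representation of the finite group $\Aut(\bigoplus\fg_i,\theta)/\prod A_{i,*}$. Let $\rho$ be an irreducible summand in which $T$ has a non-zero component $T_\rho$.

The restriction of $\rho$ to $\prod A_i$ contains some irreducible $\bigotimes\rho_i$. By pairing with test functions in the other variables, we see that $\rho_i$ occurs in the space $\cC$ of $\fg_i$. Hence $\rho_i$ has a vector fixed by the stabilizer of a semisimple $x_i$, which we may take non-zero. Rescale the $x_i$ so that the operators $\ad x_i$ have different spectral radii and, for the complex factors, spectra that are not stable under conjugation. The stabilizer of $x=\sum x_i$ is then contained in $\prod A_i$, so it fixes a vector $w\neq0$ of $\rho$.

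The translates of $w$ span $\rho$. After translating $x$ and $w$, we may assume that $w$ is not orthogonal to $T_\rho$ for an invariant inner product. The orbit $Hx$ is closed, so $h^{-1}g$ fixes $x$ for some $h\in H$. This element fixes $w$ and negates $T_\rho$, which is a contradiction.
\end{proof}

\section{Classical transparent pairs}\label{sec:classical}

\subsection{Gaussian test functions}

Fix an indecomposable pair and a Cartan involution $\tau$ commuting with $\theta$. The compact group $K=A^\tau$ has the same components as $A$. Put $K_*=K\cap A_*$ and
$$Z=\{X\in\fp \mid [X,\tau X]=0\}.$$
Let $R$ be the ring of complex-valued polynomials on the real vector space $\fp$, modulo the ideal generated by the coordinates of $[X,\tau X]$. We do not pass to the radical.

\begin{lemma}\label{lem:gauss}
\textup{a)} If an irreducible representation of $A/A_*$ occurs in $\cS^*(\fp)^{A_*}$, then its dual occurs in $R^{K_*}$.

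\textup{b)} An irreducible representation of $\pi_0(K)$ inside $R$ which does not vanish identically on $Z$ is visible.
\end{lemma}

\begin{proof}
Let $B$ be the real Killing form and $\psi(X)=\exp(\frac12B(X,\tau X))$. The functions $\varphi\psi$, for polynomial $\varphi$, are dense in the Schwartz space. Let $d$ be the least degree of a $\varphi$ such that $T(\varphi\psi)\neq0$ for some $T$ in the given representation. For $\zeta\in\fh^{-\tau}$, regarded as a vector field on $\fp$, we have
$$\zeta(\varphi\psi)=(\zeta\varphi)\psi+B(\zeta,[X,\tau X])\varphi\psi .$$
Take $\varphi$ of degree $d-2$. Then $T$ kills the left-hand side by invariance, and the first term on the right by minimality. So $\varphi\mapsto T(\varphi\psi)$ descends to the degree $d$ part of $R$. This gives a non-zero $K$-invariant pairing and proves a).

An element $X\in Z$ is semisimple, with elliptic and hyperbolic parts $\frac12(X\pm\tau X)$. Its stabilizer in $A$ is therefore $\tau$-stable, and has the same image in $\pi_0(A)$ as $K_X$. Evaluation at $X$ is a $K_X$-invariant functional, which proves b).
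\end{proof}

\subsection{Traces}

In the rest of this section, $(\fg_\C,\fh_\C)$ is one of
\begin{equation}\label{eq:list}
\begin{gathered}
\text{AII: }(\fsl_{2n},\fsp_{2n}),\ n\geq3,\qquad \text{AIII: }(\fsl_{p+q},\fs(\fgl_p+\fgl_q)),\ p>q,\\
\text{BDI: }(\fso_{p+q},\fso_p+\fso_q),\ p\geq q+3,\qquad\text{CII: }(\fsp_{2p+2q},\fsp_{2p}+\fsp_{2q}),\\
\text{DIII: }(\fso_{2n},\fgl_n),\ n\geq5.
\end{gathered}
\end{equation}
Let $E$ be the standard representation of $\fg_\C$. In these ranges, an automorphism of $\fg_\C$ commuting with $\theta$ is induced either by an automorphism $\alpha$ of $\End E$ or, in type A only, by $-\alpha$ for an antiautomorphism $\alpha$. Let $\omega$ be the sign character of $K$ that separates the two cases.

For $F=\R$, let $x$ and $y$ be the components of the generic element $X$ in $\fp^{\tau}$ and $\fp^{-\tau}$. Both subspaces are contained in $Z$. Let $L$ be the subgroup of $\GL(E)$, $\OO(E)$ or $\Sp(E)$ fixed by $\theta$ and $\tau$. Whenever $\theta$, $\tau$ or $\theta\tau$ is a conjugation in $\End E$, denote the conjugating element by $t$, $u$ or $v$, respectively, normalized to have square one.

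For $F=\C$, put instead $x=X$ and $y=\tau X$, which become independent generic elements of $\fp$. Let $L$ be the subgroup fixed by $\theta$, and define only $t$.

In both cases $x$ and $y$ are commuting elements of $\End E\otimes R$. The group $L$ acts on $R$ and is normalized by $K$, and $L^0$ has the same invariants as $K^0$. Moreover, $L$ is a product of general linear, symplectic and orthogonal groups, and $E$ is a sum of their standard representations and duals. The commutant of $L$ is spanned by those of $1,t,u,v$ that are defined. Orthogonal factors occur only in the following cases, where $V$ and $W$ are the eigenspaces of $t$:
\begin{enumerate}
\item[(a)] $(\fsl_{p+q}(\R),\fs(\fgl_p(\R)+\fgl_q(\R)))$, with $L=\OO(V)\times\OO(W)$;
\item[(b)] the complex pair BDI, with $L=\OO(V)\times\OO(W)$;
\item[(c)] the pair BDI of a sum of two real quadratic spaces, with $L=\OO(V_+)\times\OO(V_-)\times\OO(W_+)\times\OO(W_-)$, where the signs refer to $u$;
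\item[(d)] $(\fso(n,n),\fgl_n(\R))$, with $L=\OO_n$.
\end{enumerate}

\begin{proposition}\label{prop:traces}
The ring $R^L$ is a sum of visible characters of $K$.
\end{proposition}

\begin{proof}
By the first fundamental theorems of invariant theory \cite{Wey,Pro}, the ring $R^L$ is generated by the traces $\tr(\gamma x^ay^b)$ with $\gamma\in\{1,t,u,v\}$. By cyclicity, such a trace vanishes if $a>0$ and $\gamma$ anticommutes with $x$, and similarly for $y$. Now $t$ anticommutes with $x$ and $y$, whereas $u$ anticommutes with $y$, and $v$ with $x$. We are left with the generators
$$\tr(x^ay^b),\qquad\tr(ux^a),\qquad\tr(vy^b).$$
Define characters of $K$ by $\alpha(\gamma)=\varepsilon_\gamma\gamma$. Then $\tr(\gamma x^ay^b)$ transforms by $\varepsilon_\gamma\omega^{a+b}$. By Lemma \ref{lem:gauss}b), if several characters are carried by functions which are non-zero at the same point of $Z$, all their products are visible.

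Consider type AII. For $F=\C$ only $\omega$ can occur, and it is carried by $\tr(x^3)$, which is not zero on $\fp^\tau$. For $F=\R$ exactly one of $u,v$ is defined, say $u$, the other case being symmetric. The complexification of $\fp^\tau$ consists of the traceless self-adjoint operators commuting with $u$. As $n\geq3$, the function $\tr(x^3)$ is not zero on it. So all the characters of the generators are carried by non-zero polynomials on $\fp^\tau$, and we evaluate at a generic point.

In the other types $\omega$ plays no role: in type AIII, $t$ commutes with $\gamma$, so $a+b$ is even. Thus the first family of generators is $K$-invariant, and the other two have characters $\varepsilon_u$ and $\varepsilon_v$, with $\varepsilon_u\varepsilon_v=\varepsilon_t$. If at most one non-trivial character occurs, we evaluate on $\fp^\tau$ or $\fp^{-\tau}$.

So assume that both families contain non-constant elements and that $\varepsilon_t$, $\varepsilon_u$, $\varepsilon_v$ are all non-trivial. Then $\dim V=\dim W$, and the type is CII or DIII. With $*$ denoting the adjoint, $t^*=\epsilon t$, where $\epsilon=1$ for CII and $\epsilon=-1$ for DIII. Write $tu=\kappa ut$. If $\tr(ux^a)\neq0$, conjugation by $t$ gives $\kappa=(-1)^a$, and taking adjoints gives $u^*=\kappa u$. Likewise $v^*=\kappa v$. Since $v$ is proportional to $ut$ and $(ut)^*=\epsilon ut$, we get $\kappa=\epsilon$. This leaves two cases.

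$\bullet$ The pair is $(\fso^*(2n),\fgl_{n/2}(\mathbb H))$. Then $x$ and $y$ are given by quaternionic Hermitian matrices $b$ and $c$, the set $Z$ is defined by $bc+cb=0$, and $\tr(ux)$, $\tr(vy)$ are non-zero multiples of $\tr b$, $\tr c$. We evaluate at two orthogonal non-zero idempotents.

$\bullet$ The pair comes from a sum of two quaternionic Hermitian spaces. As the three characters are non-trivial, $K$ permutes the joint eigenspaces $V_\pm,W_\pm$ of $t$ and $u$ transitively. So they have the same quaternionic dimension $m$.

If $m\geq2$, take $x$ and $y$ given by rank one maps $W_+\to V_+$ and $W_-\to V_+$ with orthogonal images. Then $xy=yx=0$, while $\tr(ux^2)$ and $\tr(vy^2)$ are non-zero.

If $m=1$, the self-adjoint operators $x^2$ and $y^2$ are scalar on each of the four symplectic planes. Say that $x^2$ is $r$ on $V_+\oplus W_+$ and $r'$ on $V_-\oplus W_-$, and that $y^2$ is $s$ on $V_+\oplus W_-$ and $s'$ on $V_-\oplus W_+$. The two families of generators are divisible by $r-r'$ and $s-s'$, respectively, and in $R$ we have
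$$2(r-r')(s-s')=\tr(tx^2y^2)=0.$$
So $\varepsilon_u\varepsilon_v$ does not occur, and $\varepsilon_u$, $\varepsilon_v$ are visible separately.
\end{proof}

\subsection{Pfaffians}

It remains to study the semi-invariants of the orthogonal factors. The next lemma gives their vanishing in $R$ itself, and not just on $Z$.

\begin{lemma}\label{lem:pfaffian}
Let $\cA=\cA_0\oplus\cA_1$ be a $\Z_2$-graded $\C$-algebra of $2m\times2m$ matrices over a commutative $\C$-algebra. Assume that both parts are stable under the transposition $*$ and that $\cA_1$ is traceless. Let $x\in\cA_1$ be skew, and assume that every skew element of $\cA_0$ lies in $\cA_1x$. Then, for skew $z_i\in\cA_i$,
$$\Pf(z_0+z_1)=\Pf(-z_0+z_1).$$
If $\Pf$ vanishes on the skew elements of $\cA_1$, it vanishes on all skew elements of $\cA$.
\end{lemma}

\begin{proof}
On skew elements, $\Pf$ is killed by the vector fields $z\mapsto az+za^*$ for $a\in\cA_1$, since $\tr a=0$. The same holds for $z\mapsto\Pf(-z_0+z_1)$. So it suffices to prove that a polynomial $\Phi$ killed by these fields and vanishing on odd elements is zero.

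Otherwise, let $\Phi_k$ be the lowest non-zero term of its Taylor expansion at $x$. It vanishes on odd elements, and it is invariant under translation by every $ax+xa^*$. A skew element $z_0=ax$ of $\cA_0$ satisfies $ax+xa^*=2z_0$. Hence $\Phi_k=0$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:classical}
All indecomposable pairs of the types \eqref{eq:list} are transparent.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:gauss} and Proposition \ref{prop:traces}, we only need to consider the part of $R^{K_*}$ where $L$ acts by a non-trivial character, in the cases (a)--(d).

In the first three cases $L=\prod\OO(E_i)$, with $E=\bigoplus E_i$ an orthogonal sum, and $\dim V>\dim W$. We have $x^*=-x$, while $y^*=y$ in (a) and $y^*=-y$ in (b) and (c). Let $\cA$ be the algebra generated by $x$, $y$ and the projections onto the $E_i$, graded by the parity of the degree. The characters of $L$ are the determinants $\det_S$ on the subspaces $E_S=\bigoplus_{i\in S}E_i$. By the first fundamental theorem for special orthogonal groups, the $\det_S$-semi-invariants are generated over $R^L$ by complete contractions with one volume tensor for each $i\in S$. By polarization, they are generated by the Pfaffians of the skew elements of $\cA\cap(\End E_S\otimes R)$.

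The character $\det_E$ never occurs. Indeed, the odd elements of $\cA$ exchange $V$ and $W$, so they have zero trace and, if skew, zero Pfaffian. The even monomials without $x$ are self-adjoint, so the skew even elements lie in $\cA_1x$, and Lemma \ref{lem:pfaffian} applies. We now look at each case.

$\bullet$ In case (a), $K_*$ contains the image of $\mathrm S(\OO(p)\times\OO(q))$, so $\det_E$ is the only character to consider.

$\bullet$ In case (b), the even monomials are self-adjoint, so there are no skew elements on $V$ alone or on $W$ alone. Hence $\det_V$ and $\det_W$ do not occur.

$\bullet$ In case (c) we may assume that $|S|$ is even. If some $E_i$ is zero, we can add it to $S$ or remove it. If none is, then $K_*$ contains a product of four reflections, one in each $E_i$. So let $S=\{i,j\}$. The diagonal blocks of elements of $\cA$ are self-adjoint. Hence the Pfaffians vanish unless $\dim E_i=\dim E_j$, and then they are the determinants of the blocks $M:E_i\to E_j$ of elements of $\cA$.

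If $E_i\subseteq W$ and $E_j\subseteq V$, an isomorphism between them gives a point of $\fp^{\tau}$ or $\fp^{-\tau}$ where such a determinant is non-zero. A block $V_+\to V_-$ is divisible by $xy$, so it factors through $W_+$ and also through $W_-$. Its determinant vanishes because $\dim V>\dim W$. In the same way, $\det_W$ can only occur when $m=\dim W_+=\dim W_-\leq\dim V_\pm$. In that case, consider $m$ copies of $\R^2\otimes\R^2$, where the first factor separates $V$ from $W$ and the second separates the signs. With $j$ a rotation by $\pi/2$, the operators $x=j\otimes1$ and $y=j\otimes j$ give a point of $Z$ where $xy:W_+\to W_-$ is invertible.

So every $\det_S$ that occurs is carried by a function which is not zero on $Z$. The maximal compact subgroup of $L$ maps onto $K'=\ker\varepsilon_u$. If $K=K'$ we are done. If $K\neq K'$ and $K$ does not fix $\det_S$, the only irreducible representation of $K$ above $\det_S$ is the induced one, which is visible by Lemma \ref{lem:gauss}b).

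There remains $\det_W$, when $K$ exchanges $W_+$ and $W_-$. A block $M:W_+\to W_-$ is the restriction of a self-adjoint polynomial in $x,y$, so the opposite block has the same determinant. Hence all the $\det M$ transform by the same character of $K$, which is visible. Moreover, $Mx^{2a}=x^{2a}M$. Multiplying by the adjugate of $M$ and taking traces, we get
$$\det M\cdot\tr(ux^{2a})=2\det M\cdot(\tr_{W_+}x^{2a}-\tr_{W_-}x^{2a})=0$$
for $a>0$, and likewise for $\tr(vy^{2b})$. The other generators of $R^L$ are $K$-invariant, so the second extension of $\det_W$ to $K$ does not occur.

$\bullet$ In case (d), $K$ is generated by $\OO(n)$, $\theta$ and $\tau$, so a character in $R$ is determined by its restriction to $\OO(n)$ and the parities of the degrees in $x$ and $y$. We have
$$x=\begin{pmatrix}0&b\\b&0\end{pmatrix},\qquad y=\begin{pmatrix}0&c\\-c&0\end{pmatrix},\qquad b^*=-b,\quad c^*=-c,\quad bc+cb=0.$$
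The invariants of $\OO_n$ are generated by the $\tr(b^ic^j)$ with $i,j$ even, since the other monomials are skew. Semi-invariants exist only for $n=2m$, and are generated by Pfaffians of skew polynomials in $b,c$. Lemma \ref{lem:pfaffian}, with $b$ in the role of $x$, shows that their total degree is congruent to $m$ modulo $2$. This leaves two characters. They are carried by the components of $\Pf(b+c)$ of bidegrees $(m,0)$ and $(m-1,1)$. These are non-zero at the points of $Z$ given, respectively, by $b=\diag(j,\dots,j)$, $c=0$ and by $b=\diag(j,\dots,j,0)$, $c=\diag(0,\dots,0,j)$.
\end{proof}

\section{Nice and exceptional transparent pairs}\label{sec:exceptional}

\subsection{Distributions along a nilpotent orbit}\label{sec:local}

In this section $B$ is the $F$-bilinear Killing form, $Q(X)=B(X,X)$ on $\fp$, and $\Delta$ is the dual constant coefficient operator. Dimensions are taken over $F$.

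Complete $e\in\cN$ to an $\fsl_2$-triple $(e,h,f)$ with $h\in\fh$ and $f\in\fp$. Write $\fg_\C=\bigoplus V_\lambda\otimes M_\lambda$, where $V_\lambda$ is the irreducible module of highest weight $\lambda$ and $M_\lambda$ is the space of highest weight vectors. Put
$$\fc=M_0,\qquad P_\lambda=M_\lambda\cap\fp_\C,\qquad\Sigma(e)=\sum_\lambda(\lambda+2)\dim P_\lambda .$$
The element $e$ is \textbf{distinguished} if $P_0=0$.

Let $\cO\subset\fp_\C$ be the orbit of $e$ under the connected group of $\fh_\C$. Its conormal space at $e$ is $\fp_\C^e=\bigoplus P_\lambda$. Take local coordinates $(z,y)$ in which $\cO$ is $y=0$, and consider the finite sums $\sum a_\alpha(z)\partial_y^\alpha\delta(y)$ with holomorphic coefficients, that is, the sections of the algebraic local cohomology module along $\cO$. Let $\cB_e$ be the space of $\fh_\C$-invariant germs of such sections at $e$.

A germ in $\cB_e$ is determined by its restriction $P(\partial)\delta$ to the transverse slice $e+\fp_\C^f$, where $P$ is a polynomial on $\fp_\C^e$. This restriction is invariant under $\fc\cap\fh_\C$, which acts on $\delta$ through its trace on $\fp^f_\C$. The top degree part of $P$ is the principal symbol, so it is also invariant under the elements of positive weight in $\fh_\C^e$. We give weight $\lambda+2$ to the linear forms on $P_\lambda$.

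\begin{lemma}\label{lem:weights}
If a non-zero element of $\cB_e$ is killed by $Q$ and by a power of $\Delta$, then $e$ is distinguished. Each weighted homogeneous component of the element has the same properties, and its weight $w$ satisfies
\begin{equation}\label{eq:weights}
\dim\fp-\Sigma(e)-w\in2\Z_{\geq0}.
\end{equation}
\end{lemma}

\begin{proof}
If $P_0\neq0$, then $Q$ is not zero on $\fp_\C^e$. As $\Delta$ multiplies principal symbols by this restriction, it is injective. So $P_0=0$. The Euler field $\mathcal E$ acts on $\cB_e$ in the same way as $\mathcal E-\frac12\ad h$, which is tangent to the slice. Hence it acts on the component of weight $w$ by $-(\Sigma(e)+w)/2$. The operators $Q$, $\mathcal E+\frac12\dim\fp$ and $\Delta$ span a copy of $\fsl_2$, and each component is a highest weight vector of a finite-dimensional module.
\end{proof}

We apply this as follows. Let $T\in\cC$ be non-zero. Having finite order, $T$ is killed by a power of $\Delta$ and by a power of each $\fh$-invariant polynomial without constant term. After multiplying $T$ by invariant polynomials, and by their conjugates if $F=\C$, we may assume that it is non-zero and killed by all those without constant term. There are finitely many $A_*$-orbits in $\cN$, so we can choose $e$ in an orbit which is open in the support of $T$.

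The restriction of $T$ to the slice is supported, near $e$, at $e$. If $F=\R$, the germ of $T$ thus defines a non-zero element of $\cB_e$ to which Lemma \ref{lem:weights} applies. If $F=\C$, it defines an element of $\cB_e\otimes\overline{\cB_e}$, and the lemma applies to the tensor factors. In this case, statements about $P$ refer to all these factors. Note that $P$ is constant if $e$ is regular, because the basic invariants are then coordinates on the slice \cite{KR}.

\begin{proposition}\label{prop:nice}
If $(\fg_\C,\fh_\C)$ is nice, or if $\fg_\C$ is not simple, then $\cC=0$.
\end{proposition}

\begin{proof}
For nice pairs, Sekiguchi proved that $\Sigma(e)>\dim\fp$ for all distinguished $e$ (\cite{Sek}, see also \cite{Aiz}). In the second case, $\fp_\C$ is the adjoint representation of $\fh_\C$ and $\Sigma(e)=\dim\fp+\dim\fp^e$. In both cases \eqref{eq:weights} cannot hold.
\end{proof}

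\subsection{Nilpotent orbits of exceptional pairs}

The exceptional pairs that are not nice are FII, EIII, EIV, EVI, EVII and EIX. Three of them are immediate.

\begin{lemma}\label{lem:easy}
The indecomposable pairs of types $(F_4,B_4)$, $(E_8,E_7+A_1)$ and $(E_6,F_4)$ are transparent.
\end{lemma}

\begin{proof}
In the first two cases $\Aut\fg_\C$ is connected and simply connected, so $A=A_*$. In the third, $A=A_*\times\{1,\theta\}$. The stabilizer of a semisimple element with non-zero cubic invariant is contained in $A_*$.
\end{proof}

For the other three, $\theta$ is inner. Their restricted root systems $BC_2$, $F_4$ and $C_3$ have no outer automorphisms, so the invariant polynomials are $A$-invariant. Thus, if $T$ transforms by a character $\chi$ of $A$, the modification of Section \ref{sec:local} preserves this property. We will use the following observation.
\begin{quote}
$(\dagger)$ If $\fc$ has trace zero on $\fp_\C^f$, and $s\in A$ fixes the triple and $P$, then $s$ fixes the germ of $T$. Hence $\chi(s)=1$.
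\end{quote}

As $h$ is conjugate to $e+f\in\fp$, the weighted Dynkin diagram of $e$ vanishes on the black nodes of the Satake diagram. This leaves $7$, $23$ and $10$ non-zero nilpotent orbits of $\fg_\C$ for EIII, EVI and EVII, respectively. For distinguished $e$ we have three rules.
\begin{enumerate}
\item[(R1)] $d:=\dim\fp^e$ equals $\dim\fp$ minus half the dimension of the orbit in $\fg_\C$ \cite{KR}. We have $\Sigma(e)\geq3d$.
\item[(R2)] $P_\lambda$ is a $\fc$-submodule of $M_\lambda$. For the form $B(v,(\ad f)^\lambda w)$, it is Lagrangian if $\lambda$ is odd and non-degenerate if $\lambda$ is even.
\item[(R3)] Let $\fl$ be the derived algebra of the centralizer of a Cartan subalgebra of $\fc$. If $e$ is principal in $\fl$, or of type $D_5(a_1)$ or $E_6(a_1)$, then $\theta$ acts on $M_\lambda\cap\fl$ by $(-1)^{\lambda/2}$.
\end{enumerate}
Rule (R2) holds because $\theta$ multiplies the form by $(-1)^\lambda$. For (R3), note that $\theta$ centralizes $\fc$, so it lies in the Levi subgroup corresponding to $\fl$. The automorphism $\theta_0=\theta\exp(-\frac{\pi i}2\ad h)$ fixes the triple, whose centralizer in the adjoint group of $\fl$ is trivial in the stated cases.

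By \eqref{eq:weights}, we can discard the orbits with $3d>\dim\fp$. Table \ref{tab:orbits} lists the others. The orbit dimensions, centralizers and multiplicity spaces are standard \cite{CM,LT}. We write $m_\lambda=\dim M_\lambda$, while an expression such as $M_2=1+21$ gives the dimensions of the irreducible $\fc$-summands.

\begin{table}[ht]
\begin{center}\small
\begin{tabular}{lcll}
\hline
orbit & $d$ & multiplicity spaces & conclusion\\ \hline\hline
\multicolumn{4}{c}{EIII, $(E_6,D_5+\C)$, $\dim\fp=32$}\\ \hline
$A_2+A_1$ & 9 & $m_1=8$, $m_3=6$ & $\Sigma\geq35$\\
$2A_2$ & 8 & even, $\fc=G_2$ & $\Sigma\geq32$\\
$A_3$ & 6 & $M_3=4+4$, $\fc=B_2+\C$ & $\Sigma=32$\\
$A_4$ & 2 & $\fc=\fgl_2$ & regular\\ \hline
\multicolumn{4}{c}{EVI, $(E_7,D_6+A_1)$, $\dim\fp=64$}\\ \hline
$2A_2+A_1$, $(A_3+A_1)'$ & 19, 18 & $M_5=2$ & not distinguished\\
$D_4(a_1)$ & 17 & even & $\Sigma\geq68$\\
$D_4$ & 16 & $m_2=m_{10}=1$, $m_6=14$ & $\Sigma=128$\\
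$A_3+A_2$ & 15 & $m_1=m_5=4$, $m_3=8$ & $\Sigma\geq68$\\
$A_4$ & 14 & even, $m_2=7$ & $\Sigma\geq70$\\
$A_4+A_1$ & 12 & $m_1=m_3=m_5=4$, $m_7=2$ & $\Sigma\geq63$, odd\\
$D_5(a_1)$ & 11 & $m_1=m_5=m_7=4$ & $\Sigma=74$\\
$(A_5)'$ & 10 & $M_9=2$ & not distinguished\\
$A_4+A_2$, $E_6(a_3)$ & 11, 9 & $\fc=A_1$ & \\
$A_6$, $E_6$ & 7, 4 & $\fc=A_1$ & \\
$D_5$ & 8 & $\fc=A_1+A_1$ & \\
$E_6(a_1)$ & 5 & $\fc=\C$ & $\Sigma=52$\\ \hline
\multicolumn{4}{c}{EVII, $(E_7,E_6+\C)$, $\dim\fp=54$}\\ \hline
$A_2+A_1$ & 16 & $m_1=16$ & $\Sigma\geq56$\\
$A_3$ & 12 & $m_1=0$, $m_3=16$ & $\Sigma\geq56$\\
$2A_2$ & 12 & $M_2=1+21$, $M_4=3+7$ & not distinguished\\
$(A_3+A_1)''$ & 11 & $M_2=1+1+8$, $M_4=7+8$, & $\Sigma=48$ or $64$\\
 & & $M_6=1$, $\fc=B_3$ & \\
$A_4$ & 4 & $\fc=\fgl_3$ & \\
$(A_5)''$ & 3 & $\fc=G_2$ & regular\\ \hline
\end{tabular}
\end{center}
\caption{Nilpotent orbits with $3d\leq\dim\fp$.}\label{tab:orbits}
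\end{table}

The last column follows from the rules. Each odd $\lambda$ contributes $(\lambda+2)m_\lambda/2$ to $\Sigma$, and each remaining dimension contributes at least $4$. Rule (R3) puts in $\fp^e_\C$ the weights $2,6$ for $A_3$, $A_4$ and $A_4+A_1$, the weights $2,2,6,6,10$ for $D_5(a_1)$, and the weights $2,6,10,10,14$ for $E_6(a_1)$. An orbit is marked as not distinguished when no $\fc$-submodule satisfies (R1) and (R2). Note that $A_4+A_1$ is excluded by \eqref{eq:weights}, since $w=1$ is impossible.

We shall need the following fact twice.

\begin{lemma}\label{lem:A4}
Let $e$ be distinguished of type $A_4$, in a pair of type \textup{EIII} or \textup{EVII}. There is $s\in A$ which fixes the triple and acts by $-1$ on the centre of $\fc$.
\end{lemma}

\begin{proof}
Put $m=2$ for $E_6$ and $m=3$ for $E_7$. With $U=\C^m$, we have
\begin{equation}\label{eq:A4}
\fg_\C=\fsl_5\oplus\fgl(U)\oplus\mathfrak n\oplus\mathfrak n^*,\qquad \mathfrak n=(\Lambda^2\C^5\otimes U)\oplus(\Lambda^4\C^5\otimes\Lambda^2U)\oplus(\C^5\otimes\Lambda^3U).
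\end{equation}
The centralizer $C$ of the triple in $\Aut\fg_\C$ has identity component $\GL(U)$ and one other component, which inverts the centre of $\GL(U)$. So $C$ is identified with the normalizer of $\GL(U)$ in the orthogonal group of $U\oplus U^*\subset M_6$. This quadratic space is defined over $F$. Either $U$ and $U^*$ are defined over $F$, or they are conjugate and the real points form a Hermitian space. In both cases there is an $F$-rational isometry $s$ exchanging $U$ and $U^*$. Finally, $\theta_0$ centralizes $\GL(U)$, and $\theta_0^2=1$ because $e$ is even. So $\theta_0=\pm1$ is central in $C$, and $s$ commutes with $\theta$.
\end{proof}

\subsection{The pairs of type $(E_6,D_5+\C)$}

\begin{proposition}\label{prop:EIII}
In type \textup{EIII}, the group $A$ acts trivially on $\cC$.
\end{proposition}

\begin{proof}
The fixed group of $\theta$ in the adjoint group is connected, and it is the quotient of $(G^{sc})^\theta$ by a group of order $3$. So $A_*$ consists of the elements of $A$ that are inner on $\fg_\C$. Suppose that $T\neq0$ is negated by the other elements. We go through Table \ref{tab:orbits}.

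$\bullet$ For $A_3$, the polynomial $P$ is constant. The centre of $\fc$ acts on the two summands of $M_3$ by opposite non-zero characters, $P_3$ is one of them, and the rest of $\fp^e_\C$ lies in $\fl$. So $\delta$ is not $\fc$-invariant, a contradiction.

$\bullet$ For $2A_2$, again $P$ is constant. The centralizer of the triple in $\Aut\fg_\C$ is $G_2\times\Z_2$. Its central involution is outer and, being canonical, is defined over $F$ and commutes with $\theta$. This contradicts $(\dagger)$.

$\bullet$ For $A_4$, $P$ is constant since $e$ is regular. The element $s$ of Lemma \ref{lem:A4} is outer, as the centralizer in the adjoint group is connected. This contradicts $(\dagger)$.
\end{proof}

\subsection{The pairs of type $(E_7,D_6+A_1)$}

\begin{proposition}\label{prop:EVI}
In type \textup{EVI}, the group $A$ acts trivially on $\cC$.
\end{proposition}

\begin{proof}
The group $\Aut(\fg_\C,\theta)$ is connected. So $A=A_*$ if $F=\C$. If $F=\R$, the subgroup $A_*$ has index at most two, and consists of the elements that lift to $G^{sc}(\R)$. If $A\neq A_*$, the group $\Aut\fg$ is disconnected, so $\fg$ is $\fe_{7(7)}$ or $\fe_{7(-25)}$. For these two forms the $56$-dimensional representation is real. Suppose that $T\neq0$ transforms by the non-trivial character $\chi$ of $A/A_*$.

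Six orbits remain in Table \ref{tab:orbits}. Let $C$ be the centralizer of the triple in $G^{sc}$. The Levi subgroups of types $A_4+A_2$, $A_6$, $D_5$ and $E_6$ have connected centre, so $C^0$ contains the centre $\{\pm1\}$ of $G^{sc}$. By restriction to these subgroups, the $56$-dimensional representation decomposes under the triple as follows:
\begin{align*}
A_4+A_2&:\ 4V_6+2V_4+6V_2, & E_6(a_3)&:\ 2V_8+2V_6+4V_4+4V_0,\\
A_6&:\ 2V_{10}+4V_6+2V_2, & E_6&:\ 2V_{16}+2V_8+4V_0,\\
D_5&:\ 2V_{10}+2V_8+2V_4+6V_0, & E_6(a_1)&:\ 2V_{12}+2V_8+2V_4+2V_0.
\end{align*}
Each two-dimensional multiplicity space is a real symplectic plane on which $C$ acts, with $-1$ acting as $-1$.

In the first four cases, such a plane identifies $C^0$ with the split group $\SL_2$. For $D_5$, the planes of $V_{10}$ and $V_8$ identify $C^0$ with the split group $\SL_2\times\SL_2$, as one sees from the branching $56=(32,1)+(12,2)$ to $D_6+A_1$. The element equal to $\diag(i,-i)$ in each factor is conjugate, under complex conjugation, to its negative. So its image $s$ lies in $A\setminus A_*$. As $\fc$ is semisimple, $C^0$ fixes $P$, and this contradicts $(\dagger)$.

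For $E_6(a_1)$, the group $C^0$ is the one-dimensional centre of the Levi subgroup, and $C$ has one other component, which inverts it. The plane of $V_{12}$ identifies $C$ with the normalizer of a real maximal torus in the split $\SL_2$. The normalizer of any such torus in $\mathrm{PGL}_2(\R)$ contains an element $s$ of negative determinant that inverts the torus. As $\theta_0$ lies in the torus and $\theta_0^2=1$, the element $s$ commutes with $\theta$. Thus $s\in A\setminus A_*$, and $sP=-P$.

On $\fl=\fe_6$, the element $s$ acts as the unique outer automorphism fixing the triple. Its fixed subalgebra is $\fsp_8$, in which $e$ is principal. The weights of $\fl^e$ are $2,4,6,8,10,10,14,16$. So $s$ acts by $+1$ in weights $2,6,14$ and on one line of weight $10$, and by $-1$ in weights $4,8,16$ and on another line $D$ of weight $10$. By (R3), $\fp_\C^e$ is the part of $\fl^e$ of weights $2,6,10,14$. By \eqref{eq:weights} we have $w\leq12$. Since $P$ is odd under $s$, it is therefore a non-zero multiple of the coordinate along $D$.

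We claim that $[M_4\cap\fl,M_6\cap\fl]=D$. The bracket is odd under $s$, so it suffices to see that it is not zero. The Lie algebra $\fl^e$ is the linear part of the Poisson structure of the Slodowy slice in $\fl$. As $e$ is subregular in $\fl$, the nilpotent elements of the slice form the surface $a^4+b^3+c^2=0$, where $a,b,c$ correspond to $\lambda=4,6,10$ \cite{Slo}. The Poisson structure is homogeneous and is symplectic away from the origin, so it is a non-zero multiple of the Jacobian one. Hence $\{a,b\}$ is a non-zero multiple of $c$, which proves the claim.

Since $M_4\cap\fl\subset\fh^e_\C$, the principal symbol $P$ must vanish on $[M_4\cap\fl,\fp^e_\C]$, which contains $D$. This is a contradiction.
\end{proof}

\subsection{The pairs of type $(E_7,E_6+\C)$}

We first exclude one orbit by a computation which does not depend on the real form.

\begin{lemma}\label{lem:transport}
In type \textup{EVII}, if $e$ has type $(A_3+A_1)''$, no non-zero element of $\cB_e$ is killed by $Q$ and by a power of $\Delta$.
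\end{lemma}

\begin{proof}
Suppose that $\mu$ is such an element. By Lemma \ref{lem:weights} we may take it homogeneous, and $\Sigma(e)=48$. Hence $\fp^e_\C=M_2\oplus M_6$ and $\theta=\exp(\frac{\pi i}2\ad h)$. So we may work in any model of the triple.

\textbf{Step 1: a line in the orbit.} Consider $\fe_7=\fsp_6\oplus\fg_2\oplus(\Lambda^2_0\C^6\otimes\C^7)$. The decomposition $\C^6=V_2\otimes V_1$ gives two commuting triples $(x,h',f')$ and $(\xi,h'',f'')$, whose sum we take as $(e,h,f)$. Under them,
\begin{equation}\label{eq:bigrading}
\fe_7=(V_4+V_0)\otimes V_2+V_2\otimes V_0+7(V_4\otimes V_0+V_2\otimes V_2)+14\,V_0\otimes V_0.
\end{equation}
We have $x,\xi\in\fp_\C$. From \eqref{eq:bigrading}, the space $\fp_\C^{f'}$ has dimension $12$ and $h''$ has trace zero on it. So the orbit of $x$ has dimension $42$, while $\dim\cO=43$. For $t>0$, the element $g_t=\exp(\frac12\log t\,\ad h'')$ takes $e$ to $x+t\xi$.

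\textbf{Step 2: the symbol does not vanish at $\xi$.} The polynomial $P$ is $\fc$-invariant and of weight at most $6$, so it is homogeneous of degree $k\leq1$. Assume that $k=1$. Write $e=e_1+e_2$ according to $\C^6=V_3\oplus V_1$. The centralizer of the triples of $e_1$ and $e_2$ has dimension $14+7$, so it is $\fc$. Hence $e_1,e_2$ span the $\fc$-invariants in $M_2$, and $P$ factors through the projection onto their span. The equation $Q\mu=0$ says that $P(e_1+e_2)=0$. By the Clebsch-Gordan formulas, $\xi$ projects to $\frac13(e_1-e_2)$. Thus $P(\xi)\neq0$, and this is of course also true for $k=0$.

\textbf{Step 3: a transport equation.} Let $Y$ be the germ at $x$ of the manifold obtained by moving the line $x+\C\xi$ along a complement of $\fh_\C^x$ in $\fh_\C$. It is smooth of dimension $43$ and agrees locally with $\cO$ where $t\neq0$. So $Q$ vanishes on all the conormal spaces of $Y$.

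In coordinates $(z,y)$ with $Y=\{y=0\}$, this means that the coefficients of $\partial_{y_i}\partial_{y_j}$ in $\Delta$ vanish on $Y$. Hence $\Delta$ raises the order of a section $a(z,\partial_y)\delta(y)$ by at most one. As $y_i$ acts on $a(z,\eta)$ by $-\partial/\partial\eta_i$, the induced operator on principal symbols is the Hamiltonian field of the symbol of $\Delta$ plus a holomorphic function. Up to a constant, this field is $(X,\eta)\mapsto(\eta,0)$. Since $[x,\xi]=0$, the curve $t\mapsto(x+t\xi,\xi)$ is an integral curve of it in the conormal bundle.

Continue $\mu$ along the ray $t>0$ by means of $g_t$. Trivialize the normal bundle of $Y$ along the line as $\fp^{f'}_\C/\C\xi$, and let $\phi(t)$ be the value of the principal symbol of $\mu$ at $(x+t\xi,\xi)$. The equation $\Delta^N\mu=0$ gives a linear differential equation for $\phi$ with no singularity at $t=0$, so $\phi$ is bounded near $0$. On the other hand, $g_t\xi=t\xi$, and $g_t$ has determinant $t^{-1}$ on $\fp^{f'}_\C/\C\xi$. Invariance then gives $\phi(t)=c\,t^{-1-k}$, where $c\neq0$ by Step 2. This is a contradiction.
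\end{proof}

\begin{proposition}\label{prop:EVII}
The indecomposable pairs of type \textup{EVII} are transparent.
\end{proposition}

\begin{proof}
Let $\chi$ be the character by which $A$ acts on the centre of $\fh$.

\textbf{Step 1: reduction to $\chi$.} If $F=\C$, or if the centre of $\fh$ is compact, then $\ker\chi$ is connected, and $\chi$ is the only character that can be non-trivial. Otherwise $\fp=J\oplus J$, where $J$ is the Jordan algebra of $3\times3$ Hermitian matrices over the split or the division octonions. The components of $A$ are then represented by $\pm1$ and $\pm w$, where $w$ exchanges the two summands. The points $(1,a)$, with $a$ diagonal with entries $\pm1$, are semisimple.

In the division case, $A^0$ preserves the positive cone in each summand. So the stabilizer of $(1,\diag(1,1,-1))$ lies in $A^0$, and all characters are visible. In the split case, $A^0$ preserves the signs of the two determinants. So the stabilizers of $(1,1)$ and $(1,-1)$ map into $\{1,w\}$ and $\{1,-w\}$, and all characters other than $\chi$ are visible. Hence we may exclude the division case, and assume that $T\neq0$ transforms by $\chi\neq1$.

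\textbf{Step 2: $T$ vanishes near every distinguished element of type $A_4$.} We use the triple of such an element. By (R2), (R3) and \eqref{eq:A4}, its slice is the product of a plane in $\fso_5\subset\fsl_5$ and a quadratic plane $\Pi$, which is a form of $\Lambda^3U\oplus\Lambda^3U^*$. The $F$-points of $\GL(U)$ lie in $\ker\chi$, act trivially on the first plane, and map onto $\SO(\Pi)$. The element $s$ of Lemma \ref{lem:A4} acts trivially on the first plane and by a reflection on $\Pi$.

We check that $\chi(s)=-1$. The central element of $\fh_\C$ with eigenvalues $0,\pm1$ lies in the sum of $\fsl_5$ and the centre of $\fc$. It does not lie in $\fsl_5$, because it would then have eigenvalues $\pm\frac25,\mp\frac35$ on $\C^5$, which occurs in \eqref{eq:A4}. So $s$ does not fix it.

Now, an $\SO(\Pi)$-invariant tempered distribution on $\Pi$ is $\OO(\Pi)$-invariant. This classical fact also follows from Lemma \ref{lem:gauss}a) for $\fsl_2$: the invariants of two vectors $x,y$ of a plane are generated by scalar products and by $x\wedge y$, which vanishes in $R$. Therefore the restriction of $T$ to the slice is both fixed and negated by $s$, and it vanishes.

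\textbf{Step 3: the regular orbits.} By Table \ref{tab:orbits}, Lemma \ref{lem:transport} and Step 2, the support of $T$ contains a regular $e$. Regular triples form a single orbit under $\Aut(\fg_\C,\theta)$ \cite{KR}, with stabilizer $G_2$. As $H^1(\R,G_2)$ has two elements, there are two isomorphism classes of real pairs endowed with a regular triple. Both pairs attached to $J$ in Step 1 contain one, coming from $(\fsp_6(\R),\fgl_3(\R))$. It follows that our pair is complex or split, and that all its regular nilpotent elements are conjugate under $A$.

We may then take $e$ to be a single Jordan block in the subpair $(\fsl_6(F),\fs(\fgl_3+\fgl_3))$ attached to the $3\times3$ matrices inside the split exceptional Jordan algebra. The closure of its orbit contains an element $e'$ with Jordan blocks of sizes $5$ and $1$, hence of type $A_4$. The four-dimensional space $\fp^{e'}$ already lies in $\fsl_6$, with weights $2,4,4,6$. So $e'$ is distinguished and lies in the support of $T$, which contradicts Step 2.
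\end{proof}

\section{Regularity and the Gelfand property for archimedean pairs}\label{sec:real}

\begin{theorem}\label{theo:regular}
Every symmetric pair over an archimedean local field is regular.
\end{theorem}

\begin{proof}
By restriction of scalars we may work over $\R$. By Sekiguchi's list \cite{Sek}, recalled in \cite{Rub}, the classical simple pairs that are not nice are those in \eqref{eq:list}. Here we use that AII with $n=2$ and DIII with $n=4$ are of type BDI, and that DIII with $n=3$ is of type AIII. So all indecomposable pairs are transparent, by Propositions \ref{prop:classical}, \ref{prop:nice}, \ref{prop:EIII}, \ref{prop:EVI} and \ref{prop:EVII} and Lemma \ref{lem:easy}. We conclude by Proposition \ref{prop:assembly}.
\end{proof}

To bound each multiplicity separately, we use a theorem of Adams (\cite{Ada}, see also \cite{HS}). If $G$ is a connected reductive group over $\R$ and $C$ is an involution defined over $\R$ that inverts a fundamental Cartan subgroup, then $\pi\circ C\simeq\pi^\vee$ for every irreducible $\pi$.

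\begin{lemma}\label{lem:chevalley}
For any involution $\theta$ of $G$ defined over $\R$, the involution $C$ can be chosen to commute with $\theta$.
\end{lemma}

\begin{proof}
Let $\tau$ be a Cartan involution commuting with $\theta$, and let $\fu$ be the corresponding compact form of $\fg$. Take a maximal abelian $\fs\subseteq\fu^{\theta}\cap\fu^\tau$. Its centralizer $\ft_0$ in $\fu^\tau$ is a Cartan subalgebra of $\fu^\tau$. The centralizer $\ft$ of $\ft_0$ in $\fu$ gives a fundamental Cartan subgroup. It suffices to find an automorphism of $\fu$ which is $-1$ on $\ft$ and commutes with $\theta$ and $\tau$, since it then lifts to an involution of $G$ defined over $\R$. We may assume that $\fu$ is semisimple, with no proper non-zero ideal stable under $\theta$ and $\tau$.

Let $\fl$ be the derived algebra of the centralizer of $\fs$. Then $\fl^\tau$ is abelian and $\theta$ acts on it by $-1$. So $\fl$ is a sum of copies of $\mathfrak{su}_2$, on each of which $\tau$ and $\theta$ act as rotations by $\pi$ about perpendicular axes. Order the roots lexicographically, starting with $\fs$ and continuing with $\ft_0$. The positive roots $\beta$ of $\fl$ are then simple. We normalize all root vectors $X_{\pm\alpha}$ so that they belong to a standard triple and $X_\alpha-X_{-\alpha}\in\fu$. We can choose the $X_{\pm\beta}$ so that $\theta$ acts on $\fl$ as $\Ad n$, where
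$$n=\prod_\beta\exp\tfrac\pi2(X_\beta-X_{-\beta}).$$
Both $\tau$ and $\theta'=\theta\circ\Ad n^{-1}$ preserve $\ft$ and the simple roots. The automorphism $z=\Ad n^2$ acts by signs on the root spaces and commutes with both. As $\theta(n)=n$ and $\tau(n)=n^{-1}$, we have $\theta'^2=z$ and $\tau\theta'\tau=\theta'z$. So all the elements of the group $D=\langle\tau,\theta'\rangle$, apart from $\theta'$ and $\theta'z$, have square one.

We arrange that the stabilizer in $D$ of each simple root $\alpha$ acts on its root space by signs. This is clear if $\fl=0$. If $\fl\neq0$, then $\fu$ is simple. We are free to replace $\theta$ by $\theta\tau$ from the start, so we may assume that $\theta$ is outer whenever $\tau$ is. They then induce the same diagram automorphism. Thus, if $\theta'$ fixes $\alpha$, so does $\tau$. Their commutator $z=\theta'^2$ then acts trivially on the root space, as required.

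Consequently, the $X_{\pm\beta}$ can be completed to normalized vectors $X_{\pm\alpha}$, for all simple $\alpha$, which $D$ permutes up to sign. The automorphism $C(X_{\pm\alpha})=-X_{\mp\alpha}$ preserves $\fu$, is $-1$ on $\ft$, commutes with $D$ and fixes $n$. Hence it commutes with $\theta$ and $\tau$.
\end{proof}

\begin{theorem}\label{theo:gelfand}
An archimedean symmetric pair $(G,H)$ is a GK-pair if and only if it is stable. A stable pair is a Gelfand pair \`a la Gross and a unitary Gelfand pair, and it is a Gelfand pair if $G$ is connected as an algebraic group.
\end{theorem}

\begin{proof}
A closed double coset is the support of an invariant tempered measure, so GK-pairs are stable. By Theorems \ref{theo:regular} and \ref{theo:AG}, stable pairs are GK-pairs and Gelfand pairs \`a la Gross, hence unitary Gelfand pairs. If $G$ is connected, the involution of Lemma \ref{lem:chevalley} preserves $H$. So $m(\pi)=m(\pi^\vee)$, and $m(\pi)^2\leq1$.
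\end{proof}

\section{A counterexample over every $p$-adic field}\label{sec:padic}

Let now $F$ be a non-archimedean local field of characteristic zero, $E/F$ a quadratic extension, and $\eta$ the corresponding quadratic character of $F^\times$. Let $V$ be the space of $2\times2$ Hermitian matrices over $E$, with the quadratic form $q=-\det$. Choose $c\in F^\times$ such that
$$\eta(-c)=-1.$$
Consider the orthogonal sum $W=V\oplus Fe_0$ with $q(e_0)=c$, and put $b(w,w')=q(w+w')-q(w)-q(w')$. The diagonal matrices form a hyperbolic plane. Its orthogonal complement $W_0=E\oplus Fe_0$ is anisotropic, because $-c$ is not a norm.

Let $G=\Spin(W)$, and let $\theta$ be induced by the reflection in $e_0$. Then $H=\Spin(V)=\SL_2(E)$, and it acts on $\fp\simeq V$ by $X\mapsto hX\bar h^\intercal$.

\begin{theorem}\label{theo:padic}
The pair $(G,H)$ is stable, but it is neither regular nor a unitary Gelfand pair. In particular, it is not a GK-pair.
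\end{theorem}

\begin{proof}
We proceed in five steps.

\textbf{Step 1: stability.} Non-degenerate Hermitian forms of given rank are classified by their determinants modulo norms, and the determinant maps a unitary group onto the elements of norm one. So each level set $q=a\neq0$ in $V$ is a single $H$-orbit. The null cone consists of $0$ and two non-closed orbits, which contain the matrices $\diag(a,0)$ and $\diag(0,a)$ with $\eta(a)=1$ and $\eta(a)=-1$, respectively.

We identify $G/H$ with $\{x\in W\mid q(x)=c\}$. By the above, each fibre of $x\mapsto b(x,e_0)$ contains exactly one closed $H$-orbit. As $b(\sigma(\gamma)e_0,e_0)=b(\gamma e_0,e_0)$ for all $\gamma\in G$, the pair is stable.

\textbf{Step 2: failure of regularity.} Let $v_0=\diag(1,-c)$, so that $q(v_0)=c$, and let $r$ be the reflection in $v_0$. We have $r(\diag(1,0))=\diag(0,c)$. The Clifford product $g=c^{-1}v_0e_0$ lies in $G$ and satisfies $\theta(g)=-g$. It acts on $V\subset W$ by $r$, on $e_0$ by $-1$, and hence on $\fp$ by $-r$.

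The involution $-r$ preserves $0$ and all the orbits in $\cR\fp=\{q\neq0\}$. So $g$ is admissible and, by the Gelfand-Kazhdan principle \cite[\S6]{BZ}, it fixes all $H$-invariant distributions on $\cR\fp$. However, $-r$ exchanges the two non-zero nilpotent orbits, since $\eta(-c)=-1$. The $H$-invariant measure
$$\varphi\mapsto\int_{E^2}\varphi(v\bar v^\intercal)\,dv$$
is supported on the closure of one of them, so it is not fixed by $g$.

\textbf{Step 3: two functionals of opposite parity.} For $k=1,2$, let $I_k$ be the space of locally constant functions on the non-zero isotropic vectors of $W$ such that $f(an)=\eta(a)|a|^{-k}f(n)$. These are principal series representations. They are contragredient to each other, by integration over the three-dimensional projective quadric. Define $H$-invariant functionals on $I_2$ and $I_1$, respectively, by
$$\ell(f)=\int_{\mathbb P^1(E)}f(v\bar v^\intercal),\qquad \ell'(f)=\int f(n)\,\eta(b(n,e_0))\,|b(n,e_0)|^{-2}.$$
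The second integral is over the quadric, and it is defined by analytic continuation in the exponent. This is possible because the divisor $b(n,e_0)=0$ is smooth and, as $\eta\neq1$, the distribution $\eta(z)|z|^{s}$ on $F$ has no pole at $s=-2$.

Clearly, $\ell'\circ g=\eta(-1)\ell'$. The map $c^{-1}r$ normalizes $H$ and preserves the orbit formed by the $v\bar v^\intercal$, so $\ell\circ g$ is a positive multiple of $\eta(c)\ell$. As $g^2$ acts trivially on $W$, we get
\begin{equation}\label{eq:parity}
\ell\circ g=\eta(c)\ell=-\eta(-1)\ell .
\end{equation}

\textbf{Step 4: a unitary quotient of $I_2$.} For $f\in I_2$, put $\Phi f(\gamma)=\ell(\gamma^{-1}f)$. We claim that $\Phi f$ has compact support on $G/H$. Let $x_j=\gamma_je_0$ tend to infinity. After passing to a subsequence, the lines $Fx_j$ converge to an isotropic line $Fw$. As $W$ has Witt index one, the sets of isotropic lines orthogonal to $x_j$ shrink to $Fw$.

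Choose an isotropic $w'$ with $b(w,w')\neq0$. Near the line $Fw$, the function $f(n)$ is a constant multiple of $\eta(b(n,w'))|b(n,w')|^{-2}$. So, for large $j$, the value $\Phi f(\gamma_j)$ is a multiple of
$$\int_{\mathbb P^1(E)}\eta(h_j(v))\,|h_j(v)|^{-2},\qquad h_j(v)=b(\gamma_j(v\bar v^\intercal),w'),$$
where the Hermitian form $h_j$ is anisotropic. Such a form is proportional to the norm form of the quaternion division algebra, so it has a similitude whose multiplier is not a norm from $E$. This similitude preserves the measure $|h_j|^{-2}$ on $\mathbb P^1(E)$ and changes the sign of $\eta\circ h_j$. The integral is therefore zero, which proves the claim.

Thus $\Pi=\Phi(I_2)\subset C_c^\infty(G/H)$ is admissible and unitary, and hence a direct sum of irreducible representations. Its contragredient $\Pi^\vee=(\ker\Phi)^\perp\subset I_1$ is isomorphic to $\overline\Pi\subset C_c^\infty(G/H)$. Evaluation at $e_0$ gives an $H$-invariant functional $\ell''$ on $\Pi^\vee$ which is non-zero on every irreducible summand. By \eqref{eq:parity}, $\ell''$ and $\ell'$ have opposite parities under $g$.

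\textbf{Step 5: $\ell'$ is not zero on $\Pi^\vee$.} We use the chart $u\mapsto u+\diag(1,q(u))$ of the quadric, for $u\in W_0$. In it, the elements of $I_2$ are $O(|u|^{-4})$, so they are integrable. The pairing with $I_1$ is the integral over $W_0$, and $\ell$ is the integral over the plane $E=e_0^\perp$. The group $G$ induces on the chart all the translations and, up to dilations, all the rotations of $W_0$.

By Witt's theorem, a function $f\in\ker\Phi$ thus has integral zero over every affine plane with a normal vector in the open set
$$\Omega=\{u\in W_0\mid q(u)\in cF^{\times2}\}.$$
That is, its Fourier transform vanishes on $\Omega$. Hence $\Pi^\vee$ contains every $f'\in C_c^\infty(W_0)\subset I_1$ whose Fourier transform is supported in $\Omega$. For such a function, $\ell'(f')$ is a non-zero constant times the value of the distribution $\eta(z)|z|^{-2}$ on
$$\varphi(z)=\int_Ef'(u+ze_0)\,du .$$
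The Fourier transform of $\varphi$ is the restriction of that of $f'$ to $Fe_0$, and $F^\times e_0\subset\Omega$. So $\varphi$ can be any element of $C_c^\infty(F)$ with integral zero. As $\eta(z)|z|^{-2}$ is not a multiple of the Haar measure, $\ell'(f')\neq0$ for some $f'$.

Therefore $\ell'$ is non-zero on some irreducible summand $\pi$ of $\Pi^\vee$. The representation $\pi$ is unitary, and the restrictions of $\ell'$ and $\ell''$ to it are non-zero and of opposite parities. So $m(\pi)\geq2$. The last assertion follows from Theorem \ref{theo:AG}.
\end{proof}

\end{document}
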